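\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\title{A note on Sarnak's bass note problem for $\mathrm{SO}(p,q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Nm}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\tG}{\widetilde{\Gamma}}

\begin{document}

\begin{abstract}
We determine the bass note spectrum for an infinite family of symmetric spaces of higher rank. Let $p+q$ be odd and $q\geq 2$. If $p-q\geq 49$, then every finite volume quotient of the symmetric space of $\SO(p,q)$ has first Laplace eigenvalue exactly $q(p-2)$. If $p-q\geq 5$, then the same holds with at most finitely many exceptions, so that the bass note spectrum is finite.
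\end{abstract}

\maketitle

\section{Introduction}

The bass note of a locally symmetric space of finite volume is the bottom of the non-zero spectrum of its Laplacian. In his Chern lectures \cite{Sa} Sarnak posed the problem of describing the bass note spectrum, which is the set of all bass notes that occur for a given local geometry. A central theme is whether this set is rigid or fills out intervals. The hyperbolic plane is very flexible. Even the bass notes of arithmetic surfaces accumulate at every point of $[0,\frac14]$, see \cite{HM, Ma, HP}. We refer to \cite{KMP} for $2$-orbifolds and to \cite{HPRT} for dimension three. For irreducible symmetric spaces of higher rank, property (T) keeps the bass notes away from zero. However, one expects their exact values to depend on the generalized Ramanujan conjecture, and we are not aware of any such space whose bass note spectrum has been determined. We show that for most odd orthogonal groups the problem has an unconditional and very simple answer. The reason is that a single non-tempered eigenvalue lies below all the others and almost always occurs.

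\subsection{The main result}

Let $p>q\geq 2$ with $p+q$ odd, and let
\begin{equation}
	X=X_{p,q}=\SO(p,q)/{\rm S}({\rm O}(p)\times {\rm O}(q)).\nonumber
\end{equation}
This is an irreducible symmetric space of rank $q$ and dimension $pq$, and $G=\SO(p,q)$ is its full isometry group. The metric is normalized in Section~\ref{sec:space}; for $q=1$ our normalization would give curvature $-1$. Given a lattice $\Gamma\subseteq G$, we write $\lambda_1(\Gamma)$ for the infimum of the non-zero spectrum of the Laplacian on $L^2(\Gamma\backslash X)$. We allow $\Gamma$ to have torsion and to be non-uniform. The bass note spectrum is
\begin{equation}
	{\rm Bass}(X)=\{\lambda_1(\Gamma)\colon \Gamma\subseteq G\text{ a lattice}\}.\nonumber
\end{equation}
The following is a summary of Theorem~\ref{th:detail} below.

\begin{theorem}\label{th:main}
Let $q\geq 2$ and let $p+q$ be odd. If $p-q\geq 49$, then
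\begin{equation}
	{\rm Bass}(X_{p,q})=\{q(p-2)\}.\nonumber
\end{equation}
If $p-q\geq 5$, then $\lambda_1(\Gamma)=q(p-2)$ for all but finitely many conjugacy classes of lattices $\Gamma$. In particular, ${\rm Bass}(X_{p,q})$ is finite.
\end{theorem}

\subsection{The methods}

The argument has an analytic part and an arithmetic part. The analytic part starts with a Bochner formula, which gives $\lambda_1(\Gamma)\geq q(p-2)$ for every $\Gamma$. Test functions alone can not show that this bound is attained exactly. We therefore prove that there is a second gap: functions obtained by summing over totally geodesic copies of $X_{p-1,q}$ have no spectrum strictly between $q(p-2)$ and $(q+2)(p-4)$. Among these functions is an explicit non-negative subsolution, which is supported in a tube around the subspaces. Since sums of subsolutions are subsolutions, we do not need to know how the subspaces intersect. It follows that $q(p-2)$ is an eigenvalue as soon as the tube has small relative volume.

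In the arithmetic part we estimate this volume by Siegel's formula, uniformly in the field of definition. For $p-q\geq 49$ this finishes the proof. For $p-q\geq 5$ it leaves the subgroups of finitely many lattices. A subgroup which fails the volume test has to act almost transitively on quadrics modulo every integer, and we show that there are only finitely many such subgroups.

Several of the ingredients have well known predecessors. The Bochner formula is of the type introduced by Matsushima \cite{Mat}, whose relation to property (T) is explained in \cite{Pa}, and we make no claim of novelty for Proposition~\ref{pr:bochner}. The second gap is an integrated version of the analysis of $K$-types in \cite{HT}. Our subsolution is a truncation of a vector in the discrete series of the hyperboloid, see \cite{St}.

\subsection{Further discussion}

The closest earlier work is that of Burger, Li and Sarnak \cite{BLS}, who showed that the spectrum of $L^2(G/H)$ belongs to the automorphic dual of $G$ for rational subgroups $H$. Applied to $H=\SO(p-1,q)$, this produces $q(p-2)$ in the closure of the spectra of the congruence covers of a given quotient. The corresponding representations can also be constructed by theta lifting, see \cite{RS}. Restrictions on the small eigenvalues of congruence quotients follow from Arthur's classification, see \cite{BC}. The new point in Theorem~\ref{th:main} is that one never has to pass to a cover.

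Let us add some comments on the statement.
\begin{itemize}
	\item The bottom of the spectrum of $X$ itself is $\sum_{j=1}^q(\frac{p+q}{2}-j)^2$. In the range of Theorem~\ref{th:main} this is larger than $q(p-2)$. Thus, in contrast to \cite{HM}, it is not a limit of bass notes of growing quotients.
	\item One should think of the first eigenfunctions as theta lifts of holomorphic cusp forms of half-integral weight $\frac{p-q}{2}$, that is, as relatives of the Saito-Kurokawa lifts. This picture plays no role in the proof, and neither does Arthur's classification.
	\item The number $49$ has not been optimized. Some restriction of this kind is to be expected, since cusp forms of small weight and level need not exist.
	\item We do not treat $p-q\in\{1,3\}$, where the second gap closes. We also do not treat even $p+q$. In that case there are lattices defined by quaternionic forms, which do not contain the subspaces that we use.
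\end{itemize}

\section{Notation and Preliminaries}

From now on $q\geq 2$, $p-q\geq 5$ and $n=p+q$ is odd. In particular $n\geq 9$. We put
\begin{equation}
	\lambda_{\ast}=q(p-2),\quad \lambda'=(q+2)(p-4)\quad\text{and}\quad \theta=\lambda'-\lambda_{\ast}=2(p-q)-8>0.\nonumber
\end{equation}
For real $s\geq 0$ we write $s!=\int_0^{\infty}t^se^{-t}dt$.

\subsection{The symmetric space}\label{sec:space}

We use coordinates $(\xi,\eta)\in\R^p\times\R^q$, and $G$ is the special orthogonal group of $|\xi|^2-|\eta|^2$. Let $K={\rm S}({\rm O}(p)\times{\rm O}(q))$. For a real $p\times q$ matrix $a$ we set
\begin{equation}
	Y_a=\left(\begin{matrix}0&a\\ a^{\top}&0\end{matrix}\right),\nonumber
\end{equation}
and view it as a left invariant vector field on $G$. If $a=E_{i\alpha}$ is a matrix unit, we write $Y_{i\alpha}$. The metric on $X$ is normalized so that the $Y_{i\alpha}$ are orthonormal. On right $K$-invariant functions the Laplacian is then $\Delta=-\sum_{i,\alpha}Y_{i\alpha}^2$. We normalize the Casimir operator $\mathcal{C}$ so that it agrees with $\Delta$ on such functions. For a lattice $\Gamma$ we equip $\Gamma\backslash G$ and $\Gamma\backslash X$ with their invariant probability measures, both denoted by $\mu$.

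The group $G$ acts on the hyperboloid
\begin{equation}
	\mathcal{H}=\{(\xi,\eta)\colon |\xi|^2-|\eta|^2=1\}.\nonumber
\end{equation}
The $K$-orbits on $\mathcal{H}$ are the level sets of $u=|\eta|^2$, and the smooth $K$-invariant functions are the smooth functions of $u\in[0,\infty)$. On functions on $\mathcal{H}$ the element $Y_{i\alpha}$ acts by $-(\eta_{\alpha}\partial_{\xi_i}+\xi_i\partial_{\eta_{\alpha}})$. On functions that only depend on $\eta$ we have
\begin{equation}
	\mathcal{C}=-\sum_{\alpha}\partial_{\eta_{\alpha}}^2-\mathcal{E}(\mathcal{E}+n-2),\quad\text{where }\mathcal{E}=\sum_{\alpha}\eta_{\alpha}\partial_{\eta_{\alpha}}.\label{eq:casimir}
\end{equation}

\subsection{Lattices and quadratic forms}\label{sec:lattices}

Let $\Gamma\subseteq G$ be a lattice. By Margulis' theorem \cite[Chapter~IX]{Mar} it is arithmetic. The adjoint groups of type $B$ are special orthogonal groups, and the commensurator of an arithmetic subgroup of an adjoint group consists of rational points, see \cite{PR}. This gives the following data:
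\begin{itemize}
	\item a totally real field $F\subseteq\R$, with degree $d$ and discriminant $D$;
	\item a quadratic space $(V,Q)$ over $F$, which has signature $(p,q)$ at the given real place $v_0$ and is positive definite at the other real places;
	\item an isometry $V_{v_0}\cong\R^p\times\R^q$ and an $\mathcal{O}_F$-lattice $L\subseteq V$ such that $\Gamma$ is a subgroup of finite index in $\SO(L)$.
\end{itemize}
We write $B(x,y)=Q(x+y)-Q(x)-Q(y)$, and $\Nm$ denotes the absolute norm.

By a \emph{pair} we mean an $\mathcal{O}_F$-lattice $L\subseteq V$ together with a fractional ideal $\fa$ containing $Q(L)$. Its discriminant is the positive integer
\begin{equation}
	\delta(L,\fa)=[L^{\sharp}\colon L],\quad\text{where }L^{\sharp}=\{x\in V\colon B(x,L)\subseteq\fa\}.\nonumber
\end{equation}
For a prime ideal $\fp$ we consider the lattice
\begin{equation}
	L^{(\fp)}=\{x\in L\colon Q(x)\in\fp\fa\text{ and }B(x,L)\subseteq\fp\fa\}\nonumber
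\end{equation}
and put $r_{\fp}=\dim L^{(\fp)}/\fp L$. We call the pair \emph{reduced} if $r_{\fp}<\frac n2$ for all $\fp$. The passage from $L$ to $L^{(\fp)}$ is one of Watson's transformations \cite{Wa}.

\begin{lemma}\label{lm:reduced}
Every lattice $\Gamma\subseteq G$ stabilizes a reduced pair.
\end{lemma}
\begin{proof}
Choose a $\Gamma$-stable pair $(L,\fa)$ with minimal discriminant. Then $(L^{(\fp)},\fp\fa)$ is another $\Gamma$-stable pair. Since $[L\colon L^{(\fp)}]=\Nm\fp^{n-r_{\fp}}$, its discriminant is $\delta(L,\fa)\cdot\Nm\fp^{2(n-r_{\fp})-n}$. Minimality gives $2r_{\fp}\leq n$, and $n$ is odd.
\end{proof}

\subsection{Sums over geodesic subspaces}\label{sec:sums}

Let $\Gamma\subseteq\SO(L)$ be as above and let $m\in F$ be totally positive. Fix a non-empty $\Gamma$-stable set
\begin{equation}
	\Omega\subseteq\{x\in L\colon Q(x)=m\}.\nonumber
\end{equation}
For $x\in\Omega$ and $z=gK\in X$ we set $u_x(z)=u(g^{-1}x/\sqrt m)$. Geometrically, this is $\sinh^2$ of the distance from $z$ to the copy of $X_{p-1,q}$ attached to $x^{\perp}$. For $U>0$ we define the tube
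\begin{equation}
	T(\Omega,U)=\{z\in\Gamma\backslash X\colon u_x(z)<U\text{ for some }x\in\Omega\}.\nonumber
\end{equation}
Finally, for $\Phi\in C_c(\mathcal{H})$ we put
\begin{equation}
	\Theta[\Phi](g)=\sum_{x\in\Omega}\Phi(g^{-1}x/\sqrt m).\nonumber
\end{equation}
The map $\Theta$ is $G$-equivariant.

\begin{lemma}\label{lm:L2}
The sum is locally finite and $\Theta[\Phi]\in L^2(\Gamma\backslash G)$. If $\Phi$ is smooth, then $\Theta[\Phi]$ is a smooth vector in $L^2(\Gamma\backslash G)$.
\end{lemma}
\begin{proof}
The vectors in $\Omega$ are bounded at the definite places, which gives local finiteness. For the same reason $|\Theta[\Phi]|^2$ is majorized by the theta series of a Schwartz-Bruhat function on $V(\mathbb{A}_F)^2$. By Weil's criterion \cite[Proposition~8]{We}, theta series attached to $V^r$ are integrable over the adelic quotient of the orthogonal group if $n$ exceeds the Witt index by more than $r+1$. This applies since $n-q=p>3$. All derivatives of $\Theta[\Phi]$ are sums of the same kind, which proves the last claim.
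\end{proof}

\section{Spectral estimates}

In this section we prove the lower bound for the bass note and derive a geometric criterion for equality.

\subsection{The first gap}

\begin{proposition}\label{pr:bochner}
For every lattice $\Gamma\subseteq G$, the spectrum of $\Delta$ on $L^2(\Gamma\backslash X)$ is contained in $\{0\}\cup[\lambda_{\ast},\infty)$.
\end{proposition}
\begin{proof}
Let $f\in C_c^{\infty}(\Gamma\backslash G)$ be real valued and right $K$-invariant, and put $h_{a,b}=Y_aY_bf$. The commutators $[Y_a,Y_b]$ lie in the Lie algebra of $K$, so that $h_{a,b}=h_{b,a}$. We have $[[Y_a,Y_c],Y_e]=Y_{\{a,c,e\}}$ with
\begin{equation}
	\{a,c,e\}=(ac^{\top}-ca^{\top})e-e(a^{\top}c-c^{\top}a).\nonumber
\end{equation}
Integrating by parts twice gives
\begin{equation}
	\langle h_{a,b},h_{c,e}\rangle=\langle h_{c,b},h_{a,e}\rangle-\langle Y_bf,Y_{\{a,c,e\}}f\rangle.\label{eq:swap}
\end{equation}
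We first take $c=b$ and $e=a$ and sum over all matrix units $a$ and $b$. Since $\sum_a\{a,b,a\}=(2-n)b$, we obtain
\begin{equation}
	\sum_{i,j,\alpha,\beta}\Vert h_{i\alpha,j\beta}\Vert^2=\Vert\Delta f\Vert^2+(n-2)\langle\Delta f,f\rangle.\label{eq:b1}
\end{equation}
Next we take $(a,b,c,e)=(E_{i\alpha},E_{j\beta},E_{j\alpha},E_{i\beta})$ in \eqref{eq:swap}. Then $\{a,c,e\}=(\delta_{ij}-1)E_{j\beta}$, and summing over all indices yields
\begin{equation}
	\sum_{i,j,\alpha,\beta}\langle h_{i\alpha,j\beta},h_{j\alpha,i\beta}\rangle=\sum_{\alpha,\beta}\Big\Vert\sum_ih_{i\alpha,i\beta}\Big\Vert^2+q(p-1)\langle\Delta f,f\rangle.\label{eq:b2}
\end{equation}
By Cauchy-Schwarz the left hand side of \eqref{eq:b2} is at most that of \eqref{eq:b1}. The terms with $\alpha=\beta$ show that the first sum on the right of \eqref{eq:b2} is at least $q^{-1}\Vert\Delta f\Vert^2$. Therefore
\begin{equation}
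	(1-q^{-1})\Vert\Delta f\Vert^2\geq(q(p-1)-n+2)\langle\Delta f,f\rangle=(q-1)(p-2)\langle\Delta f,f\rangle.\nonumber
\end{equation}
As $q\geq 2$, this reads $\Vert\Delta f\Vert^2\geq\lambda_{\ast}\langle\Delta f,f\rangle$. By completeness $C_c^{\infty}(\Gamma\backslash X)$ is a core for $\Delta$, and the claim follows from the spectral theorem.
\end{proof}

\subsection{The second gap}

We fix $\Omega$ as in Section~\ref{sec:sums}. Put $w=\eta_1+\sqrt{-1}\eta_2$ and
\begin{equation}
	\square=\sum_i(Y_{i1}+\sqrt{-1}Y_{i2})^2,\qquad\overline{\square}=\sum_i(Y_{i1}-\sqrt{-1}Y_{i2})^2.\nonumber
\end{equation}
These operators are adjoint to each other on the smooth vectors of $L^2(\Gamma\backslash G)$. For an integer $k\geq 0$ and $\varphi,\psi\in C_c^{\infty}([0,\infty))$ we define
\begin{equation}
	[\varphi,\psi]_k=\langle\Theta[w^k\varphi(u)],\Theta[w^k\psi(u)]\rangle.\nonumber
\end{equation}
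With $c=k+\frac q2$ we further introduce the ordinary differential operators
\begin{align}
	\mathsf{L}_k&=-4u\partial^2-(2q+4k)\partial-(2u\partial+k)(2u\partial+k+n-2),\nonumber\\
	\mathsf{R}&=4(1+u)\partial^2+2p\partial\quad\text{and}\nonumber\\
	\mathsf{S}_k&=4c(c+1)(1+u)+(c+1)u\,(2p+8(1+u)\partial)+u^2\mathsf{R}.\nonumber
\end{align}
By \eqref{eq:casimir} we have $\mathcal{C}(w^k\varphi)=w^k\mathsf{L}_k\varphi$.

\begin{lemma}\label{lm:ladder}
We have $\mathsf{R}\mathsf{L}_k=\mathsf{L}_{k+2}\mathsf{R}$ and
\begin{equation}
	[\mathsf{R}\varphi,\psi]_{k+2}=\frac{(k+1)(k+2)}{c(c+1)}\,[\varphi,\mathsf{S}_k\psi]_k.\label{eq:adjoint}
\end{equation}
Furthermore, $\mathsf{S}_k\mathsf{R}=\Pi_k(\mathsf{L}_k)$ for the polynomial
\begin{equation}
	\Pi_k(\lambda)=(\lambda+k(k+n-2))\cdot(\lambda-(q+k)(p-2-k)).\nonumber
\end{equation}
\end{lemma}
\begin{proof}
Write $\partial_{\pm}=\partial_{\eta_1}\pm\sqrt{-1}\partial_{\eta_2}$ and recall that $|\xi|^2=1+u$ on $\mathcal{H}$. On functions of $\eta$ we find that
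\begin{equation}
	\square=pw\partial_++(1+u)\partial_+^2\quad\text{and}\quad\overline{\square}=p\overline{w}\partial_-+(1+u)\partial_-^2.\nonumber
\end{equation}
We have $\partial_+w=\partial_-\overline{w}=0$, $\partial_-w=2$, $\partial_+u=2w$ and $\partial_-u=2\overline{w}$. This gives $\square(w^k\varphi)=w^{k+2}\mathsf{R}\varphi$ and
\begin{multline}
	\overline{\square}(w^{k+2}\psi)=w^k\big(4(k+1)(k+2)(1+u)\psi\\ +(k+2)|w|^2(2p\psi+8(1+u)\psi')+|w|^4\mathsf{R}\psi\big).\label{eq:lower}
\end{multline}
We expand the right hand side into spherical harmonics in $\eta$. A harmonic of degree $k$ which transforms like $w^k$ under rotations of $(\eta_1,\eta_2)$ is a multiple of $w^k$. Moreover, the mean of $|w|^{2j}$ over the unit sphere is $j!/\prod_{i<j}(\frac q2+i)$. Thus the components of degree $k$ of $w^k|w|^2$ and $w^k|w|^4$ are
\begin{equation}
	\frac{k+1}{c}\,uw^k\quad\text{and}\quad\frac{(k+1)(k+2)}{c(c+1)}\,u^2w^k.\nonumber
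\end{equation}
It follows that the component of degree $k$ of \eqref{eq:lower} is $\frac{(k+1)(k+2)}{c(c+1)}w^k\mathsf{S}_k\psi$. Harmonics of different degrees have no $\SO(q)$-type in common, so that their images under $\Theta$ are orthogonal. Now \eqref{eq:adjoint} follows from the adjointness of $\square$ and $\overline{\square}$.

The Casimir operator commutes with $\square$, with $\overline{\square}$ and with the projection to degree $k$. Hence $\mathsf{R}\mathsf{L}_k=\mathsf{L}_{k+2}\mathsf{R}$ and $\mathsf{S}_k\mathsf{L}_{k+2}=\mathsf{L}_k\mathsf{S}_k$. In particular $\mathsf{S}_k\mathsf{R}$ commutes with $\mathsf{L}_k$. Let $j\geq 0$ and $t=k+2j$. Modulo polynomials of degree less than $j$ we have
\begin{align}
	\mathsf{L}_ku^j&\equiv-t(t+n-2)u^j\quad\text{and}\nonumber\\
	\mathsf{S}_k\mathsf{R}u^j&\equiv 2j(2j+p-2)\cdot(2c+2j)(2c+2j+p-2)u^j\nonumber\\
	&=(t-k)(t+k+n-2)\cdot(t-k+p-2)(t+k+q)u^j=\Pi_k(-t(t+n-2))u^j.\nonumber
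\end{align}
The numbers $t(t+n-2)$ are distinct. Thus $\mathsf{L}_k$ has a simple eigenpolynomial of each degree, and $\mathsf{S}_k\mathsf{R}$ agrees with $\Pi_k(\mathsf{L}_k)$ on all of them. Differential operators that agree on all polynomials are equal.
\end{proof}

\begin{proposition}\label{pr:gap}
Let $\varphi\in C_c([0,\infty))$ and $f=\Theta[\varphi(u)]\in L^2(\Gamma\backslash X)$. Then the spectral measure $\nu_f$ of $f$ with respect to $\Delta$ is supported in $\{0,\lambda_{\ast}\}\cup[\lambda',\infty)$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lm:L2} and uniform approximation we can assume that $\varphi$ is smooth. Applying Lemma~\ref{lm:ladder} with $k=2$ and then with $k=0$ gives positive constants $C_1$ and $C_2$ such that
\begin{equation}
	0\leq[\mathsf{R}^2\varphi,\mathsf{R}^2\varphi]_4=C_1[\mathsf{R}\varphi,\mathsf{R}\Pi_2(\mathsf{L}_0)\varphi]_2=C_2[\varphi,\Pi_0(\mathsf{L}_0)\Pi_2(\mathsf{L}_0)\varphi]_0.\nonumber
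\end{equation}
In other words, $\int\Pi\,d\nu_f\geq 0$ for
\begin{equation}
	\Pi(\lambda)=\lambda(\lambda+2n)(\lambda-\lambda_{\ast})(\lambda-\lambda').\nonumber
\end{equation}
Let $h$ be an even function with $\widehat{h}\in C_c^{\infty}(\R)$. By finite propagation speed $h(\sqrt{\Delta})$ is given by convolution with a smooth, compactly supported and bi-$K$-invariant function on $G$. Therefore $h(\sqrt{\Delta})f=\Theta[\varphi_1(u)]$ for some $\varphi_1\in C_c^{\infty}([0,\infty))$, and we obtain
\begin{equation}
	\int\Pi(\lambda)|h(\sqrt{\lambda})|^2d\nu_f(\lambda)\geq 0.\nonumber
\end{equation}
By density this holds for all even Schwartz functions $h$. Since $\Pi$ is negative on $(\lambda_{\ast},\lambda')$, the measure $\nu_f$ vanishes there. The interval $(0,\lambda_{\ast})$ is excluded by Proposition~\ref{pr:bochner}.
\end{proof}

\subsection{A criterion}

We call a lattice $\Gamma$ \emph{exceptional} if $\lambda_{\ast}$ is not an eigenvalue of $\Delta$ on $L^2(\Gamma\backslash X)$.

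\begin{proposition}\label{pr:criterion}
Suppose that $\Gamma$ is exceptional. Then, for every $\Omega$ as in Section~\ref{sec:sums} and every $U>2q/\theta$, we have
\begin{equation}
	\mu(T(\Omega,U))\geq\frac{\theta-2q/U}{\lambda'}.\nonumber
\end{equation}
\end{proposition}
\begin{proof}
Note that $\mathsf{L}_0=-4u(1+u)\partial^2-(2q+2nu)\partial$. For $\psi(u)=(1+u)^{1-\frac p2}$ one computes $\mathsf{L}_0\psi=\lambda_{\ast}\psi$ and
\begin{equation}
	\mathsf{L}_0(\psi\cdot(U-u))=\psi\cdot(\lambda_{\ast}(U-u)+2q-\theta u)\leq\kappa\,\psi\cdot(U-u),\quad\text{where }\kappa=\lambda_{\ast}+\frac{2q}{U}.\nonumber
\end{equation}
Let $\varphi=\psi\cdot\max(U-u,0)$. By Kato's inequality we have $\Delta\varphi(u_x)\leq\kappa\varphi(u_x)$ on $X$ in the sense of distributions. Summing over $x\in\Omega$, we see that $f=\Theta[\varphi(u)]$ satisfies $\Delta f\leq\kappa f$. This function is non-zero, non-negative, locally Lipschitz and square integrable, and it vanishes outside $T(\Omega,U)$. Testing against $\chi^2f$, for a compactly supported Lipschitz function $\chi$, gives
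\begin{equation}
	\Vert\nabla(\chi f)\Vert^2\leq\kappa\Vert\chi f\Vert^2+\Vert f\nabla\chi\Vert^2.\nonumber
\end{equation}
We let $\chi$ increase to $1$ with $\Vert\nabla\chi\Vert_{\infty}\to 0$ and obtain $\int\lambda\,d\nu_f\leq\kappa\Vert f\Vert^2$.

Since $\Gamma$ is exceptional, Proposition~\ref{pr:gap} shows that $\nu_f$ is supported in $\{0\}\cup[\lambda',\infty)$. Its mass at $0$ is $(\int f\,d\mu)^2\leq\mu(T(\Omega,U))\Vert f\Vert^2$. Thus $\lambda'(1-\mu(T(\Omega,U)))\leq\kappa$, which is the claim.
\end{proof}

\section{The volume of tubes}

Our next task is to find sets $\Omega$ with small tubes. The first lemma is a case of a theorem of Chalk \cite{Ch}, and the proof is that of Macbeath \cite{Mac}.

\begin{lemma}\label{lm:chalk}
Every fractional ideal $\fa$ of $F$ contains a totally positive element $m$ with $\Nm m\leq D^{\frac12}\Nm\fa$.
\end{lemma}
\begin{proof}
Let $m\in\fa$ be totally positive of minimal norm. If $\Nm m>D^{\frac12}\Nm\fa$, then Minkowski's theorem gives $0\neq t\in\fa$ with $|t_v|<m_v$ at all real places $v$. The elements $m\pm t$ are totally positive and $\Nm(m+t)\Nm(m-t)<(\Nm m)^2$. This is a contradiction.
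\end{proof}

We set
\begin{equation}
	\beta=\frac52\cdot\frac{(2\pi)^{\frac n2}}{(\frac n2-1)!}\quad\text{and}\quad J(U)=\frac{(2\pi)^{\frac n2}}{(\frac p2-1)!\,(\frac q2-1)!}\int_0^U(1+u)^{\frac p2-1}u^{\frac q2-1}du.\nonumber
\end{equation}

\begin{proposition}\label{pr:volume}
Let $(L,\fa)$ be a reduced pair stabilized by $\Gamma$, and let $m$ be as in Lemma~\ref{lm:chalk}. Then $\Omega=\{x\in L\colon Q(x)=m\}$ is non-empty and
\begin{equation}
	\mu(T(\Omega,U))\leq\frac52\cdot\frac{J(U)\,\beta^{d-1}}{\delta(L,\fa)^{\frac12}D^{\frac n4}}.\nonumber
\end{equation}
\end{proposition}
\begin{proof}
On $V\otimes_{\Q}\R$ we use the Lebesgue measure in coordinates in which $Q$ is a signed sum of squares at every real place. Siegel's formula states that
\begin{equation}
	\int_{\Gamma\backslash X}\sharp\{x\in\Omega\colon u_x(z)<U\}\,d\mu(z)=\frac{{\rm covol}(\fa)}{{\rm covol}(L)}\cdot\alpha_{\infty}\prod_{\fp}\alpha_{\fp}.\label{eq:siegel}
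\end{equation}
Here $\alpha_{\fp}$ is the density at $m$ of the image under $Q$ of the Haar probability measure on $L_{\fp}$, taken with respect to the Haar probability measure on $\fa_{\fp}$. Similarly, $\alpha_{\infty}$ is the volume of $\{Q=m,\,u<U\}$ with respect to $dx/dQ$. See \cite{We}. No average over the genus is needed, because $\Spin(V)$ and $\Spin(x^{\perp})$ have Tamagawa number one and $\Spin(V)$ has strong approximation. The left hand side of \eqref{eq:siegel} is an upper bound for $\mu(T(\Omega,U))$.

We start with the archimedean terms. We have ${\rm covol}(\fa)=D^{\frac12}\Nm\fa$. The dual of $L$ with respect to ${\rm Tr}_{F/\Q}B$ is $\mathfrak{d}^{-1}\fa^{-1}L^{\sharp}$, where $\mathfrak{d}$ is the different. Therefore
\begin{equation}
	2^{nd}{\rm covol}(L)^2=\delta(L,\fa)(D\Nm\fa)^n.\nonumber
\end{equation}
The image of the Lebesgue measure on $\R^r$ under $x\mapsto|x|^2$ has density $\pi^{\frac r2}s^{\frac r2-1}/(\frac r2-1)!$ at $s$. Using this with $r=p$ and $r=q$ at $v_0$, and with $r=n$ at the other places, we find
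\begin{equation}
	\frac{{\rm covol}(\fa)}{{\rm covol}(L)}\alpha_{\infty}=\frac{D^{\frac{1-n}{2}}}{\delta(L,\fa)^{\frac12}}\Big(\frac{\Nm m}{\Nm\fa}\Big)^{\frac n2-1}\Big(\frac{2\beta}{5}\Big)^{d-1}J(U)\leq\frac{(2\beta/5)^{d-1}J(U)}{\delta(L,\fa)^{\frac12}D^{\frac n4}}.\label{eq:arch}
\end{equation}

We turn to the finite places. Put $P=\Nm\fp$ and scale $Q$ so that $\fa_{\fp}=\mathcal{O}_{\fp}$. Let $\varrho$ be the rank of $B$ on $L/\fp L$. If $\fp$ is odd, then $\varrho=n-r_{\fp}\geq 5$. If $\fp\mid 2$, then $Q$ is additive and Frobenius-semilinear on the radical of $B$, so that its kernel there has codimension at most one. Thus $\varrho\geq n-r_{\fp}-1\geq 4$. By Fourier inversion
\begin{equation}
	\alpha_{\fp}=\sum_{\chi}\overline{\chi(m)}g(\chi),\quad\text{where }g(\chi)=\int_{L_{\fp}}\chi(Q(x))dx\nonumber
\end{equation}
and $\chi$ runs through the additive characters of $\mathcal{O}_{\fp}$. There are $(1-P^{-1})P^k$ characters of conductor $\fp^k$ for $k\geq 1$. For each of them, opening the square gives
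\begin{equation}
	|g(\chi)|^2\leq{\rm Vol}\{y\in L_{\fp}\colon B(y,L_{\fp})\subseteq\fp^k\}\leq P^{-k\varrho}.\nonumber
\end{equation}
Hence $|\alpha_{\fp}-1|\leq P^{-\frac32}$ for odd $\fp$, and $|\alpha_{\fp}-1|\leq P^{-1}$ for $\fp\mid 2$. We conclude that
\begin{equation}
	0<\prod_{\fp}\alpha_{\fp}\leq\Big(\frac32\cdot\frac{\zeta(\frac32)}{\zeta(3)(1+2^{-\frac32})}\Big)^d\leq\Big(\frac52\Big)^d.\nonumber
\end{equation}
In particular \eqref{eq:siegel} is positive, so that $\Omega\neq\emptyset$. Together with \eqref{eq:arch} this completes the proof.
\end{proof}

Combining Proposition~\ref{pr:criterion} and Proposition~\ref{pr:volume}, we see that every reduced pair stabilized by an exceptional lattice satisfies
\begin{equation}
	\frac{\theta-2q/U}{\lambda'}\leq\frac52\cdot\frac{J(U)\,\beta^{d-1}}{\delta(L,\fa)^{\frac12}D^{\frac n4}}\quad\text{for all }U>\frac{2q}{\theta}.\label{eq:key}
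\end{equation}

\section{The bass note theorem}

It remains to exploit \eqref{eq:key}. We first show that it is impossible if $p-q$ is large. For the other signatures we bound the commensurability classes of exceptional lattices, and then treat the subgroups of a fixed lattice.

\subsection{Large signature}

\begin{proposition}\label{pr:large}
If $p-q\geq 49$, then there are no exceptional lattices.
\end{proposition}
\begin{proof}
Put $y=2\theta/9\geq 20$ and $U=q/(2y)$. Then $\frac n2=q+\frac{9y}{8}+2$ and $p-4=q+\frac{9y}{4}$. The left hand side of \eqref{eq:key} is
\begin{equation}
	\frac{y/2}{(q+2)(q+9y/4)}\geq\frac{2}{(q+2)(9+q/5)}.\label{eq:lhs}
\end{equation}
From $s!\geq t^se^{-t}$ we get $(2\pi v)^s/s!\leq(2\pi/y)^se^{yv}$ for all $s,v\geq 0$. Therefore
\begin{align}
	J(U)&\leq 2\pi\cdot\frac{(2\pi(1+U))^{\frac p2-1}}{(\frac p2-1)!}\cdot\frac{(2\pi U)^{\frac q2}}{(\frac q2)!}\leq y\Big(\frac{2\pi}{y}\Big)^{\frac n2}e^{y+q}\nonumber\\
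	&=\frac{4\pi^2}{y}\Big(\frac{2\pi e}{y}\Big)^q\Big(e\Big(\frac{2\pi}{y}\Big)^{\frac98}\Big)^y\leq 2\Big(\frac67\Big)^qe^{-6}\leq\frac{1}{200}\Big(\frac67\Big)^q.\nonumber
\end{align}
Here we used $\pi e/10<6/7$ and $e(\pi/10)^{9/8}<e^{-0.3}$. Since $n\geq 53$, the same inequality for $s!$ gives $\beta\leq 50(\pi/10)^{n/2}e^{20}<1$. Thus the right hand side of \eqref{eq:key} is at most $(6/7)^q/80$. This is smaller than \eqref{eq:lhs}, because
\begin{equation}
	160\Big(\frac76\Big)^q\geq 160\Big(1+\frac q6+\frac{q(q-1)}{72}\Big)>(q+2)\Big(9+\frac q5\Big).\nonumber
\end{equation}
So no reduced pair satisfies \eqref{eq:key}, and we conclude by Lemma~\ref{lm:reduced}.
\end{proof}

\subsection{The commensurability classes}

\begin{proposition}\label{pr:classes}
There is a constant $\delta_0=\delta_0(p,q)$ such that $\delta(L,\fa)\leq\delta_0$ for every reduced pair stabilized by an exceptional lattice. Furthermore, every exceptional lattice is conjugate to a subgroup of one of finitely many groups $\SO(L)$, where $(L,\fa)$ is reduced.
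\end{proposition}
\begin{proof}
We use \eqref{eq:key} with $U=4q/\theta$. Since $(\frac n2-1)!\geq(\frac72)!>10$, we obtain
\begin{equation}
	\delta(L,\fa)^{\frac12}D^{\frac n4}\ll_{p,q}4^{-d}(4\pi^2)^{\frac{nd}{4}}.\nonumber
\end{equation}
By Odlyzko's unconditional bounds \cite{Od}, totally real fields of sufficiently large degree satisfy $D\geq 40^d>(4\pi^2)^d$. Thus $d$ is bounded, and then so are $D$ and $\delta(L,\fa)$. By Hermite's theorem there are finitely many possibilities for $F$. After scaling $Q$ by a totally positive element, we can take $\fa$ from a fixed set of integral representatives of the narrow class group. Then $L$ is an integral quadratic lattice of rank $n$ and bounded discriminant. Such lattices fall into finitely many isometry classes, see \cite[\S 103]{OM}.
\end{proof}

\subsection{The subgroups of a fixed lattice}

We now fix a reduced pair $(L,\fa)$ and put $\Gamma_0=\SO(L)$. Let $\mathbf{G}$ and $\widetilde{\mathbf{G}}$ be the restrictions of scalars from $F$ to $\Q$ of $\SO(V)$ and $\Spin(V)$. For $\Gamma\subseteq\Gamma_0$ we write $\tG$ for the preimage of $\Gamma$ in $\widetilde{\mathbf{G}}(\Q)$. The image of $\tG_0$ has finite index $\iota$ in $\Gamma_0$, so that the image of $\tG$ has index at most $\iota$ in $\Gamma$.

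For a prime $\ell$ let $\cK_{\ell}$ be the stabilizer of $L\otimes\Z_{\ell}$ in $\widetilde{\mathbf{G}}(\Q_{\ell})$, and put $\cK=\prod_{\ell}\cK_{\ell}$. We will use the following known results.
\begin{enumerate}
	\item[(A)] The natural map from the profinite completion of $\tG_0$ to $\cK$ is surjective and has finite kernel. This is strong approximation together with Kneser's solution \cite{Kn} of the congruence subgroup problem for spin groups in at least $8$ variables and of real rank at least $2$.
	\item[(B)] For large $\ell$, every proper subgroup of $\widetilde{\mathbf{G}}(\F_{\ell})$ lies in a proper algebraic subgroup, which is defined by equations of degree bounded independently of $\ell$. This follows from Nori's work \cite{No} and is stated in this form in \cite[\S 2]{Br}.
	\item[(C)] For large $\ell$, no proper closed subgroup of $\cK_{\ell}$ maps onto $\widetilde{\mathbf{G}}(\F_{\ell})$. See \cite[Window~9]{LS}.
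	\item[(D)] For odd $n\geq 9$, no proper closed connected subgroup of $\SO(n)$ is transitive on the sphere $S^{n-1}$. See \cite{MS, Bo}.
\end{enumerate}

\begin{lemma}\label{lm:orbits}
Let $x\in L$ with $Q(x)$ totally positive. There is $c(x)>0$ such that
\begin{equation}
	\sharp(\tG x'\bmod ML)\geq c(x)\cdot\sharp(\tG_0x\bmod ML)\nonumber
\end{equation}
for all exceptional lattices $\Gamma\subseteq\Gamma_0$, all $x'\in\tG_0x$ and all integers $M\geq 1$.
\end{lemma}
\begin{proof}
Take $\Omega=\Gamma x'$ and $U=4q/\theta$, and let $\Lambda$ be the stabilizer of $x'$ in $\Gamma_0$. By unfolding, the mean of $\sharp\{y\in\Omega\colon u_y(z)<U\}$ over $\Gamma\backslash X$ is $[\Lambda\colon\Lambda\cap\Gamma]/[\Gamma_0\colon\Gamma]$ times the corresponding mean for the orbit $\Gamma_0x$. The latter is finite and only depends on $x$. Thus Proposition~\ref{pr:criterion} gives $[\Lambda\colon\Lambda\cap\Gamma]\gg_x[\Gamma_0\colon\Gamma]$. If $\Lambda_M\supseteq\Lambda$ is the stabilizer of $x'\bmod ML$ in $\Gamma_0$, then
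\begin{equation}
	\frac{\sharp(\Gamma x'\bmod ML)}{\sharp(\Gamma_0x\bmod ML)}=\frac{[\Lambda_M\colon\Lambda_M\cap\Gamma]}{[\Gamma_0\colon\Gamma]}\geq\frac{[\Lambda\colon\Lambda\cap\Gamma]}{[\Gamma_0\colon\Gamma]}\gg_x1.\nonumber
\end{equation}
Replacing $\Gamma$ by $\tG$ costs at most a factor $\iota$.
\end{proof}

Let $k$ be a field of characteristic zero. We call $y\in V\otimes_{\Q}k$ \emph{regular} if $Q(y)$ is invertible in $F\otimes_{\Q}k$, and we let $\mathbf{S}_y$ be the $k$-variety defined by $Q=Q(y)$. Over $\overline{k}$ this is a product of $d$ spheres. In particular it is irreducible of dimension $d(n-1)$.

\begin{lemma}\label{lm:transitive}
Let $\mathbf{H}$ be a proper algebraic $k$-subgroup of $\mathbf{G}_k$ which has a Zariski dense orbit on $\mathbf{S}_y$ for some regular $y$. Then $\mathbf{H}$ stabilizes a non-zero totally isotropic $F\otimes k$-submodule of $V\otimes k$.
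\end{lemma}
\begin{proof}
Let $\mathfrak{n}$ be the Lie algebra of the unipotent radical of $\mathbf{H}$, and let $W$ be the span of $\mathfrak{n}(V\otimes k)$. Then $W^{\perp}$ is the common kernel of $\mathfrak{n}$. If $\mathfrak{n}\neq 0$, then $W\cap W^{\perp}$ is non-zero by Engel's theorem and has the required properties.

Suppose that $\mathfrak{n}=0$. To derive a contradiction we can assume that $k=\C$ and that $\mathbf{H}$ is connected. After conjugation, a maximal compact subgroup $H$ of $\mathbf{H}(\C)$ lies in $\SO(n)^d$. It is Zariski dense in $\mathbf{H}$, so that all $H$-invariant polynomials are constant on $(S^{n-1})^d$. Invariant polynomials separate the orbits of a compact group, and therefore $H$ is transitive on $(S^{n-1})^d$. By (D) it maps onto each factor $\SO(n)$. Since $H$ is a proper subgroup and $\SO(n)$ is simple, its image in some pair of factors is the graph of an automorphism. All automorphisms of $\SO(n)$ are inner, and such a graph is not transitive on $S^{n-1}\times S^{n-1}$.
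\end{proof}

The use of pseudo-finite fields in the next proof follows \cite{HrP}.

\begin{lemma}\label{lm:primes}
There is $\ell_0$ such that $\tG$ maps onto $\widetilde{\mathbf{G}}(\F_{\ell})$ for all primes $\ell>\ell_0$ and all exceptional lattices $\Gamma\subseteq\Gamma_0$.
\end{lemma}
\begin{proof}
Suppose that for infinitely many $\ell$ there is an exceptional $\Gamma^{(\ell)}$ for which this fails. Choose a non-principal ultrafilter on these primes. Let $k$ be the ultraproduct of the fields $\F_{\ell}$, which has characteristic zero. Let $A\subseteq\mathbf{G}(k)$ be the ultraproduct of the images of $\Gamma^{(\ell)}$ in $\mathbf{G}(\F_{\ell})$. By (B), a subgroup of index at most $\iota$ in $A$ is not Zariski dense. Hence the Zariski closure $\mathbf{H}$ of $A$ is a proper subgroup of $\mathbf{G}_k$.

Fix $x\in L$ with $Q(x)$ totally positive. By Lemma~\ref{lm:orbits} and (A), the orbit of $x\bmod\ell L$ under $\Gamma^{(\ell)}$ has $\gg\ell^{d(n-1)}$ elements. A polynomial of bounded degree which does not vanish identically on the reduction of $\mathbf{S}_x$ has only $O(\ell^{d(n-1)-1})$ zeros on it. Thus $Ax$ is Zariski dense in $\mathbf{S}_x$. We apply Lemma~\ref{lm:transitive} and return to the finite fields by \L o\'s's theorem. For infinitely many $\ell$ we find a prime $\fp\mid\ell$ and a totally isotropic subspace $W\subseteq L/\fp L$ of dimension $j\geq 1$, which is stable under $\Gamma^{(\ell)}$.

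If $\ell$ is large, then $\fp\nmid 2$, $\fa_{\fp}=\mathcal{O}_{\fp}$ and $L_{\fp}$ is unimodular. Let $L_1\subseteq L$ be the preimage of $W^{\perp}$. At $\fp$ it is the orthogonal sum of a unimodular lattice of rank $n-2j$ and a $\fp$-modular lattice of rank $2j$. If $2j<\frac n2$, then $(L_1,\fa)$ is reduced with $r_{\fp}=2j$. Otherwise $(L_1^{(\fp)},\fp\fa)$ is reduced with $r_{\fp}=n-2j\geq 1$. In both cases $\Gamma^{(\ell)}$ stabilizes a reduced pair of discriminant at least $\ell$. For $\ell>\delta_0$ this contradicts Proposition~\ref{pr:classes}.
\end{proof}

\begin{proposition}\label{pr:subgroups}
The group $\Gamma_0$ contains only finitely many exceptional lattices.
\end{proposition}
\begin{proof}
Suppose that $\Gamma_1,\Gamma_2,\ldots$ are distinct exceptional lattices in $\Gamma_0$, and let $H_i$ be the closure of $\tG_i$ in $\cK$. Since $\Gamma_0$ is finitely generated, the index of $\Gamma_i$ tends to infinity. By (A) so does $[\cK\colon H_i]$. After passing to a subsequence there is a closed subgroup $H\subseteq\cK$ such that, in each finite continuous quotient of $\cK$, the images of $H_i$ and $H$ agree for large $i$.

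We first claim that the projection $H_{\ell}$ of $H$ to $\cK_{\ell}$ is open for every $\ell$. Let $y\in V\otimes\Q_{\ell}$ be regular. The set $(F\otimes\Q_{\ell})^{\times}\cK_{\ell}y$ is open. By weak approximation it contains a vector $x\in L$ with $Q(x)$ totally positive. After rescaling we have $y\in\cK_{\ell}x$, and by (A) this orbit is the closure of $\tG_0x$. Lemma~\ref{lm:orbits} with $M=\ell^j$ and $j\to\infty$ now shows that $H_{\ell}y$ has positive measure in the open subset $\cK_{\ell}y$ of $\mathbf{S}_y(\Q_{\ell})$. Thus $H_{\ell}y$ is Zariski dense in $\mathbf{S}_y$ for \emph{every} regular $y$.

If $H_{\ell}$ were not Zariski dense in $\widetilde{\mathbf{G}}_{\Q_{\ell}}$, then by Lemma~\ref{lm:transitive} it would stabilize a totally isotropic submodule $W\neq 0$. Since $n$ is odd, $W^{\perp}$ contains a regular vector $y$. The orbit of $y$ would lie in the proper subspace $W^{\perp}$, which is impossible. Hence $H_{\ell}$ is Zariski dense. Its Lie algebra is therefore an ideal in $\bigoplus_{\fp\mid\ell}\mathfrak{so}(V_{\fp})$ with non-zero projection to each summand. The summands are simple over $\Q_{\ell}$, and the claim follows.

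Enlarge $\ell_0$ so that $\ell_0>nd$ and (C) holds for $\ell>\ell_0$. We use the subscript $S$ for projections to $\prod_{\ell\leq\ell_0}\cK_{\ell}$. Each $\cK_{\ell}$ is virtually pro-$\ell$, and a closed subgroup of a product of pro-$\ell$ groups for distinct primes is the product of its projections. Thus $H_S$ contains an open subgroup $\mathcal{U}=\prod_{\ell\leq\ell_0}\mathcal{U}_{\ell}$ with $\mathcal{U}_{\ell}$ pro-$\ell$. As $\mathcal{U}$ is topologically finitely generated, its Frattini subgroup is open and contains an open normal subgroup $\mathcal{U}'$ of $\cK_S$. For large $i$ we have $H_{i,S}\,\mathcal{U}'=H_S$. This gives $(H_{i,S}\cap\mathcal{U})\,\mathcal{U}'=\mathcal{U}$ and hence $H_{i,S}\supseteq\mathcal{U}$.

Finally let $\ell>\ell_0$. By Lemma~\ref{lm:primes} and (C) the group $H_i$ maps onto $\cK_{\ell}$. By Goursat's lemma $\cK_{\ell}/(H_i\cap\cK_{\ell})$ is a quotient of a closed subgroup of $\prod_{\ell'\neq\ell}\cK_{\ell'}$. Suppose that it is non-trivial. By (C) it then has a simple quotient of type $B_{(n-1)/2}$ in characteristic $\ell$, which must be a subquotient of ${\rm GL}_{nd}(\F_{\ell'})$ for some $\ell'\neq\ell$. The Sylow $\ell$-subgroups of the latter group are abelian since $\ell>nd$, while those of the former are not. We conclude that $H_i\supseteq\cK_{\ell}$.

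Altogether $H_i\supseteq\mathcal{U}\times\prod_{\ell>\ell_0}\cK_{\ell}$ for large $i$. This contradicts $[\cK\colon H_i]\to\infty$.
\end{proof}

\subsection{The endgame}

We can now state the result in full.

\begin{theorem}\label{th:detail}
Let $q\geq 2$, let $p-q\geq 5$ be odd and let $\Gamma\subseteq\SO(p,q)$ be a lattice.
\begin{enumerate}
	\item The spectrum of $\Delta$ on $L^2(\Gamma\backslash X_{p,q})$ does not meet the interval $(0,q(p-2))$.
	\item Unless $\Gamma$ belongs to one of finitely many conjugacy classes, $q(p-2)$ is an eigenvalue with a square integrable eigenfunction.
	\item If $p-q\geq 49$, then there are no exceptions in (2).
\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) is Proposition~\ref{pr:bochner}. By Proposition~\ref{pr:classes} every exceptional lattice is conjugate to a subgroup of one of finitely many groups $\Gamma_0$. By Proposition~\ref{pr:subgroups} each of these contains finitely many exceptional lattices. This proves (2). Part (3) is Proposition~\ref{pr:large}.
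\end{proof}

Theorem~\ref{th:main} is an immediate consequence.

\end{document}
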